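\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[pdftex]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exam}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\op}{\operatorname}
\newcommand{\Ham}{\op{Ham}}
\newcommand{\Symp}{\op{Symp}}
\newcommand{\Sp}{\op{Sp}}
\newcommand{\SL}{\op{SL}}
\newcommand{\Map}{\op{Map}}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
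\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\hH}{\widehat{\cH}}
\newcommand{\tH}{\widetilde{\cH}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}

\begin{document}

\title{Symplectic actions of lattices on monotone manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a lattice in a simple linear Lie group of rank at least two acts symplectically, with infinite image, on some closed monotone symplectic manifold if and only if it has a finite-dimensional unitary representation with infinite image. There is no restriction on the dimension. In particular, every homomorphism from $\SL(3,\Z)$ to $\Ham(\C P^n)$ has finite image, for every $n$.
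\end{abstract}

\section{Introduction and main results}

The Zimmer program asks how a lattice of higher rank can act on a closed manifold. For real lattices, its general obstructions compare the dimension of the manifold with the size of the lattice. Such a comparison is unavoidable, since $\SL(m,\Z)$ acts on the $m$-torus. Symplectic geometry offers obstructions which ignore the dimension. Polterovich \cite{P-growth} found one for Hamiltonian actions of non-uniform lattices on manifolds with $\pi_2=0$. Charles and Polterovich \cite{CP} derived another from quantization; it applies to projective spaces, but only to groups which cannot be approximated by unitary groups, and so to no residually finite group. Neither decides whether $\SL(3,\Z)$ embeds in $\Ham(\C P^n)$. We show that it does not, and we determine which lattices of higher rank act on monotone symplectic manifolds.

\subsection{Lattices and monotone manifolds}

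Throughout, $G$ is a connected simple linear Lie group of real rank at least two, and $\Ga\subset G$ is a lattice. We write $(M^{2n},\om)$ for a closed connected symplectic manifold of positive dimension, $\Symp(M,\om)$ for its group of $C^\infty$ symplectomorphisms, and $\Ham(M,\om)$ for the subgroup of Hamiltonian ones.

We call $(M,\om)$ {\it monotone} if
\begin{equation}\label{eq-mon}
[\om]=\kappa\, c_1(TM)\quad\text{in } H^2(M,\R)
\end{equation}
for some real $\kappa$. Necessarily $\kappa\neq0$, and both signs are allowed. Examples are the projective spaces, the Grassmannians, Fano manifolds with the anticanonical class, projective manifolds with ample canonical class, and all symplectic manifolds with $b_2=1$ and non-torsion $c_1$.

\begin{defin}
The lattice $\Ga$ satisfies {\it condition} (F) if all its finite-dimensional unitary representations have finite image.
\end{defin}

By Margulis superrigidity \cite{Ma}, every non-uniform lattice satisfies (F). So do some cocompact ones, for instance the group of norm one units in an order of a central division algebra over $\Q$ which has degree at least three and splits over $\R$.

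\begin{thm}\label{thm-main}
Let $\Ga$ satisfy {\rm (F)}, and let $(M,\om)$ be monotone. Then every homomorphism $\Ga\to\Symp(M,\om)$ has finite image.
\end{thm}

The proof is completed in Section \ref{sec-maslov}.

\begin{cor}
For all $m\geq3$ and all $n$, every homomorphism from a finite index subgroup of $\SL(m,\Z)$ to $\Ham(\C P^n)$ has finite image.
\end{cor}

The group $\op{U}(n)$ embeds in $\Ham(\C P^n)$. Thus condition (F) is necessary, and we get a criterion valid for every lattice.

\begin{cor}
The following are equivalent:
\begin{itemize}
\item[(i)] $\Ga$ acts symplectically with infinite image on some closed monotone manifold;
\item[(ii)] $\Ga$ has a Hamiltonian action with infinite image on some $\C P^n$;
\item[(iii)] $\Ga$ has a finite-dimensional unitary representation with infinite image.
\end{itemize}
\end{cor}

Monotonicity cannot be dropped from Theorem \ref{thm-main}. The next example also shows how it will be used.

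\begin{exam}\label{exam}
The group $\SL(m,\Z)$ acts symplectically on the torus $T^{2m}=(\R^m\oplus\R^{m*})/\Z^{2m}$. The action lifts to the prequantum circle bundle $Y$, a Heisenberg nilmanifold, and preserves its contact form $\theta$. Take $Y\times[t_0,t_1]$ with $0<t_0<t_1$ and the form $d(t\theta)$, and collapse the circles at both ends. We get a symplectic action on a sphere bundle over $T^{2m}$. The invariant function $t$ measures the symplectic size of the torus. At its minimum $c_1$ restricts to a negative multiple of $[\om]$, and at its maximum to a positive multiple. So the minimum rules out $\kappa>0$ in \eqref{eq-mon}, and the maximum rules out $\kappa<0$.
\end{exam}

\subsection{The manifold of equivariant maps}

We shall find the function $t$ of Example \ref{exam} in any infinite action on a monotone manifold. Superrigidity gives only measurable information, and a measurable function on $M$ has no critical points. We therefore construct $t$ on another manifold.

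Let $Y$ be an ergodic component of the volume, lifted to the bundle of frames. We consider measurable equivariant maps $Y\to M$. The basic tool is a stability theorem: a map which is almost equivariant on most of $Y$ is close to an equivariant one (Theorem \ref{thm-stab}). It implies that these maps form a smooth finite-dimensional manifold $\cH$ (Section \ref{sec-maps}). Next we show that $Y$ is a homogeneous space, and that its automorphism group acts properly and cocompactly on $\cH$ (Sections \ref{sec-transl} and \ref{sec-hom}). None of this uses monotonicity. In Section \ref{sec-maslov} we prove that $Y$ is a nilmanifold, define $t$ on $\cH$ as a Pfaffian, and compare the action with the Maslov index at an extremum of $t$.

The method leaves the following open.

\begin{question}
Let $\Ga$ satisfy {\rm (F)}. Does every homomorphism $\Ga\to\Ham(M,\om)$ have finite image when $M$ is not monotone? If $\Ga$ does not satisfy {\rm (F)} and $M$ is monotone, does every symplectic action preserve a Riemannian metric?
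\end{question}

\subsection{Bibliographical and historical remarks}

For $M=S^2$ and a large class of lattices, Theorem \ref{thm-main} is due to Franks and Handel \cite{FH}. In dimensions which are small compared with $G$, it is contained in the work of Brown, Fisher and Hurtado (see \cite{BFH}) and in the solution of the volume preserving Zimmer conjecture by Lee and Miller \cite{LM}. For $\SL(m,\Z)$ the latter requires $\dim M<m$. Lee and Miller also settle volume preserving actions of $p$-adic lattices in all dimensions. Holomorphic actions on K\"ahler manifolds were studied by Cantat and Zeghib \cite{CZ}.

The closest earlier work to Sections \ref{sec-transl} and \ref{sec-hom} is the classification of real-analytic actions with an ergodic volume by Rodriguez Hertz and Wang \cite{RHW}, who also announce a non-ergodic version. They use convergent linearizing charts, which are not available for smooth actions. The joining argument in Lemma \ref{lem-stabilizer} and the argument of Lemma \ref{lem-volume} are theirs, adapted to formal charts; recurrence along a Lyapunov hyperplane was used in this way by Katok and Spatzier \cite{KS}. Formula \eqref{eq-Psi} is Sternberg's construction of normal forms, cf. \cite{KaS}. The integration of commutator relations in Proposition \ref{prop-N} follows a scheme going back to Steinberg; for its use in dynamics see \cite{DSVX}.

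When $Y$ is a point, the manifold of equivariant maps is the fixed point set, whose smoothness is a theorem of Stowe \cite{St}. Identity \eqref{eq-maslov} is a version of the vanishing of Polterovich's action-Maslov invariant \cite{P-loop}. The same invariant governs the quantization of Hamiltonian loops in \cite{CP}.

\section{Asymptotically equivariant maps}\label{sec-stab}

\subsection{Preliminaries}

Passing to a finite cover, we assume that $G$ is the group of real points of a simply connected algebraic group. A {\it module} is a finite-dimensional real representation of $G$. Fix a finite symmetric generating set $S\ni1$ of $\Ga$, with word length $|\ga|$. A {\it $\Ga$-space} is a standard probability space $(Y,\nu)$ with an ergodic measure preserving action of $\Ga$. Maps on $Y$ are measurable and defined almost everywhere, and their convergence is convergence in measure. For functions $f_j$ on $\Ga$-spaces $Y_j$, we write $f_j=O_P(\rho_j)$ if the laws of $|f_j|/\rho_j$ are tight, and $f_j=o_P(\rho_j)$ if $f_j/\rho_j\to0$. We pass to subsequences freely.

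We use three standard facts, see \cite{Ma,Zi}.

\medskip\noindent{\bf (T)} $\Ga$ has Kazhdan's property (T). In every unitary representation, $P=|S|^{-1}\sum_{s\in S}s$ has norm at most $\la_0<1$ on the orthogonal complement of the invariant vectors. Consequently, a real function $f$ on a $\Ga$-space satisfies
\begin{equation}\label{eq-poincare}
\|f-\op{med}f\|_2\leq C\max_{s\in S}\|f\circ s-f\|_2,
\end{equation}
where $\op{med}f$ is a median. If $f$ has {\it bounded increments}, that is $|f\circ s-f|\leq C'$ for $s\in S$, then
\begin{equation}\label{eq-tail}
\nu(|f-\op{med}f|>t)\leq Ce^{-ct/C'}.
\end{equation}
The constants $\la_0,c,C$ depend only on $(\Ga,S)$.

\medskip\noindent{\bf (B)} A $\Ga$-invariant probability measure on a module, or on one of its Grassmannians, is carried by the fixed points of $G$ (Borel, Furstenberg). Hence an equivariant map from a $\Ga$-space to any of these is constant.

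\medskip\noindent{\bf (Z)} Let $Q$ be a real algebraic group and $\Ga\times Y\to Q$ a cocycle over a $\Ga$-space such that $\log^+$ of its norm is integrable for each $\ga$. Then it is cohomologous to $\pi(\ga)c(\ga,y)$, where $\pi:G\to Q$ is a continuous homomorphism and $c$ takes values in a compact group centralizing $\pi(G)$. This is Zimmer's cocycle superrigidity in the form of \cite{FM}.

\medskip
Apply (Z) to the affine group of a module $E$, in which reductive subgroups have fixed points. We find that every log-integrable solution $b:\Ga\times Y\to E$ of
\begin{equation}\label{eq-cocycle}
b(\ga\ga',y)=b(\ga,\ga'y)+\ga\, b(\ga',y)
\end{equation}
is a {\it coboundary} $u(\ga y)-\ga u(y)$.

We shall often take {\it limits}. Given $\Ga$-spaces $Y_j$ and countably many sequences of maps on them with tight laws, the joint laws of all their translates converge along a subsequence. The limit is a $\Ga$-space, because \eqref{eq-poincare} passes to it and implies ergodicity. Together with (B) this gives:

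\medskip\noindent{\bf (R)} If $u_j:Y_j\to E$ satisfy $u_j=O_P(1)$ and $u_j(\ga y)-\ga u_j(y)\to0$ for all $\ga$, then a subsequence tends to a constant in $E^G$.

\subsection{Small errors and rare errors}

The first lemma will correct errors which are small, and the second errors which are rare.

\begin{lemma}\label{lem-linear}
Let $\HH$ be a Hilbert space with the trivial action and $E$ a module. Suppose that $b_j:\Ga\times Y_j\to\HH\otimes E$ satisfy \eqref{eq-cocycle} up to $o_P(1)$, and that
$\limsup_j\nu_j(|b_j(\ga,\cdot)|>t)=O(t^{-c})$ for some $c>0$ and each $\ga$. Then along a subsequence there are $u_j=O_P(1)$ with
$$b_j(\ga,y)=u_j(\ga y)-\ga u_j(y)+o_P(1).$$
\end{lemma}

\begin{proof}
We may assume that $E$ is irreducible. The coordinates of the $b_j(\ga,\ga'y)$ in a basis of $E$ form a countable family of vectors of $\HH$. Take the limit of their Gram matrices. We get a $\Ga$-space $Y$, a field of Hilbert spaces $\HH_y$ spanned by the limiting vectors, on which $\Ga$ acts isometrically, and an exact log-integrable cocycle $b$ with values in $\HH_y\otimes E$. It suffices to show that $b$ is a coboundary. Indeed, a primitive of $b$ is a limit in measure of finite linear combinations of the spanning vectors, with coefficients depending continuously on the Gram matrix. The same combinations make sense on $Y_j$, and a diagonal sequence gives $u_j$.

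If $E$ is trivial, $b$ is a coboundary by property (T), see \cite{AD}. Otherwise, extend $Y$ by the standard Gaussian process $g$ over $\HH_y$. Then $g(b)$ is a log-integrable $E$-valued cocycle over a measure preserving action. On almost every ergodic component it has a primitive, so we get a primitive $u(y,g)$. By (B) the primitive is unique, also on any further extension. For two independent copies $g,g'$ of the process this forces
$$\sqrt2\,u\bigl(y,(g+g')/\sqrt2\bigr)=u(y,g)+u(y,g').$$
Hence $u(y,\cdot)$ has a centered Gaussian law, by P\'olya's characterization. Averaging over $g'$ shows that it lies in the first Wiener chaos. Thus $u(y,g)=g(u(y))$ with $u(y)\in\HH_y\otimes E$, and $u(y)$ is a primitive of $b$.
\end{proof}

Let $\Ga$ act by Lipschitz maps on a separable metric space. The {\it defect} of a map $\phi$ from $Y$ to this space is
$$e_\phi(y)=\max_{s\in S}d(\phi(sy),s\phi(y)).$$

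\begin{lemma}\label{lem-major}
There are $\eps_0>0$ and $K>1$, independent of $Y$, with the following property. If $\nu(e_\phi>\rho)\leq\eps\leq\eps_0$, then there is $\phi'$ with
$$\nu(\phi'\neq\phi)\leq K\eps,\qquad\nu(e_{\phi'}>K\rho)\leq\eps/2.$$
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\eps\to0$ and $K\to\infty$; we omit its index. Put $d_\ga(y)=d(\phi(\ga y),\ga\phi(y))$, so that $\nu(d_\ga>C_\ga\rho)\leq|\ga|\eps$. By the pigeonhole principle there is $\rho'$ with $\rho'/\rho\to\infty$ and $\rho'/(K\rho)\to0$ such that
$$\nu(\rho'/C\leq d_\ga\leq C\rho')=o(\eps)\quad\text{for all $\ga$ and $C$.}$$
Write $\ga\sim_y\ga'$ if $d_{\ga'\ga^{-1}}(\ga y)\leq\rho'$. The left hand side is comparable to the distance between $\ga^{-1}\phi(\ga y)$ and $\ga'^{-1}\phi(\ga'y)$. So, on any fixed ball of $\Ga$, the relation $\sim_y$ is an equivalence for $y$ outside a set of measure $o(\eps)$, which we ignore. It follows that $k(\ga)=\lim\eps^{-1}\nu(d_\ga>\rho')$ is conditionally of negative type, with $k\leq1$ on $S$. By (T), $2k(\ga)=\|\ga\xi-\xi\|^2$ for a vector $\xi$ in a unitary representation without invariant vectors, and $\|\xi\|$ is bounded in terms of $\la_0$.

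Let $\ga$ be a product of $R$ independent uniformly distributed elements of $S$. Denote by $\sigma_y$ and $\sigma_y^s$ the laws of the $\sim_y$-classes of $\ga$ and $\ga s$. Right multiplication by $s$ identifies $\sigma_{sy}$ with $\sigma_y^s$. Expanding the square gives
$$\lim\eps^{-1}\int\|\sigma_y-\sigma_y^s\|_{\ell^2}^2\,d\nu=\|P^R\xi-s^{-1}P^R\xi\|^2\leq C\la_0^{2R}.$$
Let $1-f(y)$ be the mass of the largest atom of $\sigma_y$. Then $|f(sy)-f(y)|\leq\|\sigma_y-\sigma_y^s\|_{\ell^2}$, and $f$ vanishes outside a set of measure $C_R\eps$. By \eqref{eq-poincare}, $\|f\|_2^2\leq C\la_0^{2R}\eps$. Fix a large $R$. Outside a set of measure $\eps/2$, the laws $\sigma_y^s$, $s\in S$, then share an atom of mass at least $3/4$.

Set $\phi'(y)=\ga^{-1}\phi(\ga y)$, with $\ga$ in the largest atom of $\sigma_y$ and $\ga=1$ whenever possible. Then $\nu(\phi'\neq\phi)\leq C_R\eps$ and $\nu(e_{\phi'}>C_R\rho')\leq\eps/2$, a contradiction.
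\end{proof}

Call $\phi$ {\it $\rho$-regular} if $\nu(e_\phi>K^i\rho)\leq2^{-i}$ for all $i\geq0$. Iterating Lemma \ref{lem-major}, we see that if $\eps=\nu(e_\phi>\rho)$ is small enough, then $\phi$ becomes $\rho$-regular after a change on a set of measure at most $2K\eps$.

\subsection{Stability}

A $\Ga$-manifold $W$ is {\it tame} if it has a complete Riemannian metric such that the curvature and the differential of each $\ga$ are bounded with all their covariant derivatives, and each $\ga$ changes $\min(1,\text{injectivity radius})$ by a bounded factor. The $C^k$-norm of $\ga$ is then at most $C_k^{|\ga|}$. A manifold is tame if $\Ga$ normalizes a Lie group acting on it properly and cocompactly. A quotient of a Lie group by a lattice, with an affine action of $\Ga$, is also tame.

Given a module $E$, let $\Ga$ act on the {\it frames} $F:E\to T_xW$ by
\begin{equation}\label{eq-twist}
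\ga\cdot F=D\ga\circ F\circ\ga^{-1}.
\end{equation}
A {\it framing} of an equivariant map $Y\to W$ is an equivariant lift to the bundle of frames. The logarithms of $\|F^{\pm1}\|$ then have bounded increments, so \eqref{eq-tail} applies to them.

Let $B$ be a closed Euclidean ball, possibly a point. Denote by $W^B$ the Hilbert manifold of maps $B\to W$ of Sobolev class $H^\ell$, with $\ell$ large, and by $d_0$ its Riemannian distance. We identify $W$ with the constant maps. By the chain rule, on a small ball of $W^B$ the element $\ga$ has Lipschitz constant $O(C^{|\ga|})$, with $C$ independent of the ball. Hence for large $C'$ the metric
$$d(\phi,\phi')=\sum_\ga C'^{-|\ga|}\min\bigl(1,d_0(\ga\phi,\ga\phi')\bigr)$$
is locally equivalent to $d_0$. The action is Lipschitz for $d$.

\begin{thm}\label{thm-stab}
Let $W$ be tame. Let $F_j$ be maps from $\Ga$-spaces $Y_j$ to the bundle of frames of $W$, with tight laws and with defects tending to zero, and let $x_j:Y_j\to W$ be their projections. Suppose that $\phi_j:Y_j\to W^B$ and $\rho_j\to0$ satisfy $d(\phi_j,x_j)\to0$ and $\nu_j(e_{\phi_j}>\rho_j)\to0$. Then for large $j$ there are equivariant maps $\phi_j':Y_j\to W^B$ with $d(\phi_j,\phi_j')=O_P(\rho_j)$.
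\end{thm}

\begin{proof}
We claim that there is $C$ with the following property. If $j$ is large, $\rho$ is small, and $\phi:Y_j\to W^B$ is $\rho$-regular and sufficiently close to $x_j$ in measure, then there is a $\rho/2$-regular map $\phi^+$ with
\begin{equation}\label{eq-step}
\|\log(1+d(\phi,\phi^+)/\rho)\|_2\leq C.
\end{equation}
If not, take counterexamples with $j,C\to\infty$, $\rho\to0$ and $d(\phi,x_j)\to0$. Using the exponential charts at the points $x_j$, put
$$b(\ga,y)=\rho^{-1}F_j(\ga y)^{-1}\bigl(\phi(\ga y)-\ga\phi(y)\bigr)\in H^\ell(B)\otimes E.$$
This is defined outside a set of measure $o(1)$. The action on $W^B$ is of class $C^1$, and its derivative at a constant map is $1\otimes D\ga$. So $b$ satisfies \eqref{eq-cocycle} up to $o_P(1)$. The tail condition of Lemma \ref{lem-linear} follows from regularity and from \eqref{eq-tail}, applied to the limit of the $F_j$. Let $u$ be given by that lemma. The map $\phi-\rho F_ju$ has defect $o_P(\rho)$. Changing it on a set of measure $o(1)$, we get a $\rho/2$-regular map $\phi^+$. The function in \eqref{eq-step} has bounded median. Its increments are bounded in $L^2$, since the action is Lipschitz and both maps are regular. So \eqref{eq-poincare} bounds its norm, which proves the claim.

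Now make $\phi_j$ $\rho_j$-regular and apply the claim repeatedly. The $i$-th step moves the map by more than $2^{-i}e^{t+i/2}\rho_j$ on a set of measure at most $C^2(t+i/2)^{-2}$. Hence the total displacement is $O_P(\rho_j)$, uniformly in the number of steps. For large $j$ the iteration therefore goes on forever. It converges almost everywhere to an equivariant map into the completion of $W^B$. Small closed balls of $W^B$ are complete, so the limit lies in $W^B$ on a set of positive measure, and then almost everywhere by ergodicity.
\end{proof}

\section{The manifold of equivariant maps}\label{sec-maps}

\subsection{Deformations}

\begin{prop}\label{prop-deform}
Let $h:Y\to W$ be an equivariant map to a tame manifold, with a framing $F$ by a module $E$, and let $k\geq1$.
\begin{itemize}
\item[(i)] There are equivariant maps $h_w:Y\to W$, with $w$ in a ball of $E^G$ and $h_0=h$, such that for almost every $y$ the map $w\mapsto h_w(y)$ is of class $C^k$ and has derivative $F(y)|_{E^G}$ at $0$.
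\item[(ii)] Let $p_j:Y_j\to Y$ be equivariant measure preserving maps of $\Ga$-spaces, and let $h_j':Y_j\to W$ be equivariant with $d(h'_j,hp_j)\to0$. Then $h'_j=h_{w_j}p_j$ for large $j$, with $w_j\to0$.
\end{itemize}
\end{prop}

\begin{proof}
Regard $h$ and $F$ as maps on $Y_j$. Consider equivariant maps $\phi_{j,w}:Y_j\to W$, defined for $w\in E^G$ with $|w|\leq r_j\to0$ and of class $C^1$ in $w$, such that
$$\phi_{j,0}\to h,\qquad\sup_w\bigl|\partial_w\phi_{j,w}-F|_{E^G}\bigr|\to0.$$
We claim that if $h'_j$ are equivariant and $d(h'_j,\phi_{j,0})=o_P(r_j)$, then $h'_j=\phi_{j,w_j}$ for large $j$, with $w_j=o(r_j)$.

The logarithm of $d=d(h'_j,\phi_{j,w})$ has bounded increments, unless $d=0$ almost everywhere. Define $\delta_j(w)$ by $\int d/(d+\delta_j(w))\,d\nu_j=1/2$, and put $\delta_j(w)=0$ if $d=0$. By \eqref{eq-tail}, $d=O_P(\delta_j(w))$. The function $\delta_j$ is continuous. Let $w_j$ be a point of minimum and $\delta$ the minimal value. Then $\delta=o(r_j)$, and hence $w_j=o(r_j)$. If $\delta>0$ along a subsequence, then (R) shows that $\delta^{-1}F^{-1}(h'_j-\phi_{j,w_j})$ tends to a constant $u\in E^G$. But then $\delta_j(w_j+\delta u)=o(\delta)$, contrary to minimality. This proves the claim.

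For (i), let $B$ be the unit ball of $E^G$ and $\phi_j(y)(w)=\exp_{h(y)}(r_jF(y)w)$. Its defect in $W^B$ is $O_P(r_j^2)$. Apply Theorem \ref{thm-stab} with $\rho_j=r_j^{3/2}$ and rescale $B$. We get families as in the claim, so for large $j$ the family passes through $h$ at an interior point. By (B), its derivative there is $F$ composed with a constant endomorphism of $E^G$, which is close to the identity. An affine change of the parameter gives (i). For (ii), apply the claim to $h_wp_j$, with $r_j\to0$ slowly.
\end{proof}

Call a tame manifold $W$ {\it framed} if every equivariant map from a $\Ga$-space to $W$ has a framing. In this case the space $\Map(Y,W)$ of equivariant maps is a smooth manifold, with charts $w\mapsto h_w$. Indeed, by (ii) these are local homeomorphisms. Near a given point, a transition map can be computed by evaluating at one typical $y$, where both families are immersions. So it is of class $C^k$, and $k$ is arbitrary. The tangent space at $h$ consists of the vector fields $Fw$ with $w\in E^G$.

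\subsection{Symplectic frames}\label{subsec-frames}

Let $\Ga$ act symplectically on $M$. From now on, unless another target manifold is specified, $E$ is a symplectic module of dimension $2n$. Write
$$E=V\oplus E^G,$$
where $V$ is the sum of the non-trivial irreducible submodules. The summands are symplectic and orthogonal. Let $Z$ be the centralizer of $G$ in $\Sp(E)$.

Let $\cF\to M$ be the bundle of symplectic frames, with the action \eqref{eq-twist}. It is tame, since $\Ga$ normalizes the structure group. It is framed: its tangent bundle is an extension of the product bundles with fibers $\mathfrak{sp}(E)$ and $E$, and along an equivariant map the obstruction to splitting is a log-integrable cocycle \eqref{eq-cocycle}. By (B), two equivariant maps $Y\to\cF$ with the same projection to $M$ differ by a constant element of $Z$.

Let $\hH\subset\Map(Y,\cF)$ be the set of essentially injective maps, and assume that it is not empty. Denote by $\cC$ the group of measure preserving automorphisms of $Y$ commuting with $\Ga$, with the weak topology. Put $\cH=\hH/Z$. This is a set of equivariant maps $Y\to M$.

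\begin{prop}\label{prop-H}
The group $\cC$ is a Lie group, and it acts smoothly on $\Map(Y,W)$ for every framed $W$. The set $\hH$ is open. The quotient $\cH$ is a manifold with tangent spaces $E^G$, and $\cC$ acts on it properly.
\end{prop}

\begin{proof}
Fix $F\in\hH$ and a compact neighborhood of $F$ in $\Map(Y,\cF)$. The set of $c\in\cC$ such that $Fc$ and $Fc^{-1}$ lie in it is compact, because limits of these maps have the same law as $F$ and define mutually inverse automorphisms. So $\cC$ is locally compact. The open subgroup preserving the component of $F$ acts on it faithfully by diffeomorphisms. The first assertion now follows from the theorems of Bochner and Montgomery \cite[Chapter V]{MZ}.

Suppose that non-injective maps $F_j$ tend to $F$. The relatively independent joining of $Y$ with itself over $F_j$ has an off-diagonal ergodic component, with projections $p_j,p_j'$ onto $Y$. We have $d(Fp_j,Fp_j')\to0$. By Proposition \ref{prop-deform}(ii), each of $p_j,p'_j$ is a function of the other. So the component is the graph of some $c_j\in\cC$, with $c_j\neq1$ and $F_jc_j=F_j$. Then $Fc_j^k\to F$ uniformly in $k\in\Z$. This is impossible, since a Lie group has no small subgroups. Thus $\hH$ is open.

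The group $Z$ acts freely and properly on $\hH$, whose tangent spaces are $E^G\oplus\mathfrak{sp}(E)^G$. This gives the manifold $\cH$. Finally, let $F_j\to F$ and $F_jc_jz_j\to F'$ in $\hH$. Tightness of the laws shows that $z_j$ is bounded, say $z_j\to z$. Then $Fc_j\to F'z^{-1}$, so $c_j$ converges to the automorphism $F^{-1}\circ(F'z^{-1})$. Hence the action is proper.
\end{proof}

We shall also need an a priori bound.

\begin{lemma}\label{lem-tight}
For any equivariant maps $F_j:Y_j\to\cF$ there are $z_j\in Z$ such that the laws of $F_jz_j$ are tight.
\end{lemma}

\begin{proof}
Pull back by $F_j$ a compatible almost complex structure on $M$. We get maps $q_j$ from $Y_j$ to the symmetric space of $\Sp(E)$, with $d(q_j(sy),sq_j(y))\leq C$ for $s\in S$. Choose a base point $o$ for which the image of $G$ is self-adjoint. The functions $d(q_j,zo)$ have bounded increments, uniformly in $j$ and $z\in Z$. Multiplying $F_j$ by an element of $Z$, we may assume that $f_j=d(q_j,o)$ has the least $L^2$-norm among them.

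Suppose that $\|f_j\|_2\to\infty$. By \eqref{eq-poincare}, $f_j/\|f_j\|_2\to1$ in $L^2$. The limit of $q_j$ is an equivariant map to the visual boundary, which is a union of flag manifolds. By (B) it is a constant, fixed by $G$. Being self-adjoint, $G$ also fixes the opposite point. So it commutes with the transvections along the geodesic through $o$ joining these two points, and this geodesic lies in $Zo$. By the first variation formula, moving $o$ along it towards the limit point decreases $\|f_j\|_2$ for large $j$. This is a contradiction. Hence $\|f_j\|_2$ is bounded, which gives tightness.
\end{proof}

\section{Translations}\label{sec-transl}

Deformations move an equivariant map in the directions of $E^G$. We now construct flows on $Y$ in the directions of $V$.

\subsection{Formal charts}

In this subsection $h:Y\to W$ is any equivariant map to a tame manifold, with a framing $F$ by a module $E$.

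\begin{lemma}\label{lem-charts}
There are formal maps $\psi_y:(E,0)\to(W,h(y))$ with linear part $F(y)$ such that $\ga\circ\psi_y=\psi_{\ga y}\circ\ga$. For a sequence of framings with tight laws, they can be chosen so that all the Taylor coefficients have tight laws.
\end{lemma}

\begin{proof}
Suppose that the terms $\psi^{(1)}=F,\psi^{(2)},\dots,\psi^{(k)}$ in the exponential chart are chosen. The logarithm of $\max(1,\|F^{-1}\|,\|\psi^{(i)}\|^{1/i})$ has bounded increments, hence exponential tails. The obstruction to choosing the next term is a cocycle \eqref{eq-cocycle} with values in $\op{Hom}(S^{k+1}E,E)$, bounded by a power of this maximum. So it has a primitive $u$.

For a sequence, add to $u_j$ a $G$-invariant constant so that $m_j=\exp\int\log(1+|u_j|)$ is at most twice its infimum. If $m_j\to\infty$, then $u_j=O_P(m_j)$ by \eqref{eq-poincare}, and $u_j/m_j$ tends to an invariant constant $c$ by (R). By \eqref{eq-poincare} again, $u_j-m_jc$ contradicts the choice of $u_j$. So $m_j$ is bounded.
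\end{proof}

Let $X=(G\times Y)/\Ga$ be the induced $G$-space. By Moore's theorem, every element of $G$ generating an unbounded subgroup is ergodic on $X$. Choose a fundamental domain for $\Ga$ on which $\log\|g\|$ and the word length of the return cocycle are integrable \cite{LMR,Sh}. For $x=[g,y]$ with $g$ in this domain, put $h(x)=h(y)$ and $\psi_x=\psi_y\circ g^{-1}$. An element $g'\in G$ maps the copy of $W$ over $x$ to the copy over $g'x$ by the return cocycle, and $g'\circ\psi_x=\psi_{g'x}\circ g'$.

Fix a two-dimensional subgroup $A=\exp\fa$ of a maximal split torus, generic in the sense that non-zero weights remain non-zero on $\fa$, and non-proportional weights remain non-proportional. For an open ray $\chi\subset\fa^*$, let $E^\chi$ be the sum of the weight spaces $E^\la$ with $\la\in\chi$. Call $a\in A$ {\it regular} if no non-zero weight of $E\oplus\fg$ vanishes on $\log a$. Let $E^a\subset E$ and $U^a\subset G$ be the subspace and the subgroup contracted by $a$. Denote by $\psi^K_x$ the Taylor polynomial of degree $K$ in the exponential chart, and set
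\begin{equation}\label{eq-Psi}
\Psi_x=\lim_{i\to\infty}a^{-i}\circ\psi^K_{a^ix}\circ a^i.
\end{equation}
We read this as a limit of $k$-jets at the points of $E^a$, with $K$ large compared with $k$.

To see that it exists, note that for almost every $x$ the $C^k$-norm of $a^{-i}$ is $O(e^{C_ki})$. The coefficients of $\psi_{a^ix}$ and of its inverse, the inverse injectivity radius, and the derivatives of a single step of the dynamics are all $e^{o(i)}$. For $v\in E^a$ we have $|a^iv|=O(e^{-ci})$. So the $k$-jets of $\psi^K_{a^ix}$ and of $a^{-1}\circ\psi^K_{a^{i+1}x}\circ a$ at $a^iv$ differ by at most $e^{-c(K-k)i+o(i)}$. Thus \eqref{eq-Psi} converges exponentially fast, and defines an infinite jet along $E^a$. For a sequence of charts with tight coefficients, the convergence is uniform in measure, by \eqref{eq-tail}.

We record three properties.
\begin{itemize}
\item[(a)] The Taylor series of $\Psi_x$ at $0$ is $\psi_x$, and $g\circ\Psi_x=\Psi_{gx}\circ g$ for $g\in AU^a$. In particular the jets are invertible, and $\Psi_x|_{E^a}$ is an injective immersion.
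\item[(b)] Along $E^\chi\subset E^a$, the jet $\Psi_x$ does not depend on $a$.
\item[(c)] $\Psi_x(E^a)$ is the set of points whose $a$-orbit approaches that of $h(x)$ exponentially fast.
\end{itemize}
Property (a) follows from the same estimate, as $a^iga^{-i}$ is bounded. For (b), write $\Psi_x=a'^{-i}\circ\Psi_{a'^ix}\circ a'^i$ and replace $\Psi_{a'^ix}$ by its Taylor polynomial. For (c), let $v_i$ be the coordinates of such an orbit in the charts $\psi^K_{a^ix}$. For large $K$, the difference $v_{i+1}-av_i$ decays at an arbitrarily fast exponential rate. So does $v_i-a^iv$, where $v=\lim a^{-i}v_i$. Hence $v\in E^a$, and the point is $\Psi_x(v)$.

\subsection{Flows along stable manifolds}

Return to the setting of Section \ref{subsec-frames}. Let $F\in\hH$, with projection $h:Y\to M$ and formal charts $\psi$. Since $F$ is injective, a point $x\in X$ is determined by its image in $G/\Ga$ and by $\psi_x$.

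Polynomial maps and vector fields on $E$ are graded by the weights of $\fa$. Let $\cG^a$ consist of the formal maps $\phi$ of $E$ such that all the terms of $\phi-\op{id}$, including the constant one, are contracted under conjugation by $a$. The terms of a given degree in the variables transverse to $E^a$ have bounded degree in the variables of $E^a$. So $\phi$ is an infinite jet along $E^a$, it preserves $E^a$, and $\cG^a$ is a projective limit of unipotent groups.

Formula \eqref{eq-Psi} makes sense for any formal chart whose images under $a^i$, together with their inverses, have subexponential coefficients. The group $\cG^a$ acts on such charts on the right: $\psi\cdot\phi$ is the jet of $\Psi\circ\phi$ at $0$. Indeed, $a^i\phi a^{-i}\to\op{id}$, so the new chart is again subexponential, and \eqref{eq-Psi} extends it to $\Psi\circ\phi$. Let $N^a\subset\cG^a$ be the closed subgroup preserving the measure of $X$. It acts on $X$. By (a), it is normalized by $AU^a$, and $U^a\ltimes N^a$ acts on $X$.

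For $v\in E^\chi$, let $\mu_v$ be the law of $\Psi_x(v)$ in $(G\times M)/\Ga$. We say that $F$ is {\it full} if, for some choice of the formal charts, $\mu_v=\mu_0$ for all $\chi$ and all $v\in E^\chi$.

\begin{lemma}\label{lem-stabilizer}
We have $N^a=\exp\fn^a$, where $\fn^a$ is a graded Lie algebra of formal vector fields, and evaluation at $0$ embeds $\fn^a$ in $E^a$. Let $N^\chi=\exp\fn^\chi$ be the subgroup corresponding to the weights in $\chi$. Then
$$\{v\in E^\chi:\mu_v=\mu_0\}=N^\chi(0).$$
In particular, this set is all of $E^\chi$ if and only if $\fn^\chi\to E^\chi$ is onto.
\end{lemma}

\begin{proof}
The closure of the image of $N^a$ in each unipotent quotient is contracted by a one-parameter subgroup of $A$, and so it is connected. Thus $N^a=\exp\fn^a$ for a closed $A$-invariant Lie algebra. An element of $\fn^a$ vanishing at $0$ generates a unipotent subgroup in the structure group of each bundle of finite jets. The structure group acts properly, and a probability measure is preserved, so the element is zero. Note that $N^\chi$ does not depend on $a$, by (b).

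Clearly $\mu_v=\mu_0$ on $N^\chi(0)$. Conversely, let $\mu_v=\mu_0$, and choose $1\neq b\in\exp\ker\chi$. Join two copies of $X$ relatively independently over the relation $\Psi_x(v)=h(x')$. This joining is $b$-invariant. Consider the formal map
$$\phi=\Psi_x^{-1}\circ\psi_{x'}:(E,0)\to(E,v).$$
Applying $b$ to $(x,x')$ conjugates $\phi$ by $b$. By recurrence, the weights of all its terms lie on the line $\R\chi$. Since $a^i\phi a^{-i}$ has subexponential coefficients, they lie in $\chi\cup\{0\}$. In particular $\phi$ is $b$-invariant, and so it is constant on almost every ergodic component. Both marginals of such a component are the measure of $X$. Hence the map taking $\psi_x$ to the jet of $\Psi_x\circ\phi$ preserves this measure. The same holds for $a^i\phi a^{-i}$, and for their limit $\phi_0$, the part of $\phi$ of weight zero. Therefore $\phi\phi_0^{-1}\in N^\chi$, and it takes $0$ to $v$. For the last assertion, an $A$-invariant neighborhood of $0$ in $E^\chi$ is all of $E^\chi$.
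\end{proof}

\begin{lemma}\label{lem-volume}
For every symplectic action of $\Ga$ on $M$ there are a symplectic module $E$, a $\Ga$-space $Y$ and a full map $F\in\hH$.
\end{lemma}

\begin{proof}
Take an ergodic component of the volume. By (Z), it lifts to an ergodic invariant probability measure on $\cF$, for a suitable $E$. Let $Y$ be $\cF$ with this measure, and $F$ the identity. By (b) and (c), the sets $\Psi_x(E^\chi)$ are the fiberwise coarse Lyapunov manifolds of $A$. For almost every component of the volume, the conditional measures of $\mu_0$ on these manifolds are absolutely continuous. This follows from Pesin's formula and the entropy formulas for coarse Lyapunov foliations of \cite{BRHW}; cf. \cite{RHW}.

So there is a set of $v\in E^\chi$ of positive Lebesgue measure for which $\mu_v$ charges the points that are $b$-generic for $\mu_0$. Each $\mu_v$ is $b$-ergodic, being a factor of $X$. Hence $\mu_v=\mu_0$ for these $v$, and Lemma \ref{lem-stabilizer} applies.
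\end{proof}

\subsection{Integration}

\begin{prop}\label{prop-N}
Let $F\in\hH$ be full. There is a connected Lie group $N$ with an action of $G$ by automorphisms, such that $\fn=V\oplus\fn^G$ and $V$ generates $\fn$, and a faithful measure preserving right action of $N$ on $Y$ with $\ga(yu)=(\ga y)\ga(u)$. In the induced action on $X$, the subgroups $\exp V^\chi$ are the groups $N^\chi$.
\end{prop}

\begin{proof}
Let $\chi_1,\dots,\chi_{2m}$ be the rays containing non-zero weights of $E\oplus\fg$, in cyclic order, so that $\chi_{i+m}=-\chi_i$. Work in the semidirect product of $\fg$ and the algebra of formal vector fields. For $\la\neq0$ put $\fh^\la=\fg^\la\oplus\fn^\la$, and let $\fh_i$ be the sum over $\la\in\chi_i$. Any $m$ consecutive $\fh_i$ span a nilpotent subalgebra, whose group $U^a\ltimes N^a$ acts on $X$. In particular, $[\fh^\la,\fh^\mu]\subset\fh^{\la+\mu}$ unless $\la$ and $\mu$ lie on opposite rays.

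{\it The Lie algebra.} The root spaces off a given line generate an ideal of $\fg$, and hence all of $\fg$. So a linear functional on a module which is killed by these root spaces has weight zero. By duality and fullness,
\begin{equation}\label{eq-generate}
\fh^\la=\sum_{\beta\notin\R\la}[\fg^\beta,\fh^{\la-\beta}].
\end{equation}
Let $\la,\mu$ lie on opposite rays, with $\la+\mu\neq0$. Substitute \eqref{eq-generate} in $[\fh^\la,\fh^\mu]$ and apply the Jacobi identity. All the resulting brackets involve non-collinear weights, so again $[\fh^\la,\fh^\mu]\subset\fh^{\la+\mu}$. Likewise $[\fh^\la,\fh^{-\la}]$ normalizes $\fh^\mu$ for $\mu\notin\R\la$, and then for all $\mu$ by \eqref{eq-generate}. Put $\fh^0=\sum_\la[\fh^\la,\fh^{-\la}]$. We have shown that $\fh=\fh^0\oplus\fh_1\oplus\dots\oplus\fh_{2m}$ is a finite-dimensional Lie algebra. Let $H$ be its simply connected group, with subgroups $H^0$ and $H_i$.

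{\it The relations along a line.} Let $\cA$ be the closed group of automorphisms of $X$ generated by the $H_i$. It contains the action of $G$. Let $\cZ$ consist of its central elements which cover the identity of $G/\Ga$. This is a closed subgroup of $\cC$, hence a Lie group.

Put $U_i=H_{i+1}\cdots H_{i+m-1}$. By \eqref{eq-generate}, $U_i$ and $U_{i+m}$ generate all the $H_k$, both in $H$ and in $\cA$, by relations which hold within the nilpotent groups above. A word in the groups $H_k$ has an image in $H$ and an image in $\cA$. Call it {\it $i$-admissible} if both images normalize $U_i$ and $U_{i+m}$ and induce the same automorphisms on them. Such words form a group, which contains $H_i$ and $H_{i+m}$. If an $i$-admissible word is trivial in $H$, its image in $\cA$ lies in $\cZ$.

Suppose that the image in $H$ of an $i$-admissible word centralizes $\fa$. Then its two images act in the same way on each $H_k$ with $k\neq i,i+m$, and so on all $H_k$. Such a word is therefore $k$-admissible for every $k$. It follows that each element of the connected group with Lie algebra $\fh^0\oplus\fh_i\oplus\fh_{i+m}$ is represented by an $i$-admissible word. We obtain homomorphisms
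$$f_i:Q_i\to\cA/\cZ,\qquad\op{Lie}Q_i=\fh^0\oplus\fh_i\oplus\fh_{i+1}\oplus\dots\oplus\fh_{i+m},$$
which agree on $H^0$ and on the $H_k$. They are continuous, since near the identity the representing words can be chosen continuously.

{\it All the relations.} Define a map $f$ near the identity of $H$, factor by factor, using the decomposition $H^0H_1\cdots H_{2m}$. Working inside $Q_1$, we can move the factor $H_1$ to the right of $H_{m+1}$. Working inside the nilpotent group $H_{m+2}\cdots H_{2m}H_1$, we can then move it to the end. So the decomposition $H^0H_2\cdots H_{2m}H_1$ defines the same germ $f$, and so do all cyclic shifts. Consequently $f(gg')=f(g)f(g')$ for small $g$ in $H^0$ or in any $H_k$, and small $g'\in H$. Thus $f$ is a local homomorphism, and it extends to $H$.

The pull-back of $\cA$ by $f$ is a central extension of $H$ by $\cZ$, and so it is a Lie group. Take its connected subgroup generated by the $H_i$. The Lie algebra of this subgroup is $\fg\ltimes\fn$, where $\fn$ acts trivially on $G/\Ga$. The non-zero weight spaces of $\fn$ are those of $V$, whence $\fn=V\oplus\fn^G$. We get an action of $G\ltimes N$ on $X$ covering the action on $G/\Ga$. Such an action is induced from an action of $\Ga\ltimes N$ on $Y$. It remains to divide $N$ by the kernel.
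\end{proof}

\subsection{Regularity of equivariant maps}

Keep the action of $N$ on $Y$. We show that every equivariant map is differentiable along it.

\begin{lemma}\label{lem-holder}
Let $h:Y\to W$ be an equivariant map to a tame manifold, with a framing $F$ by a module $E$. Put $D(\xi,y)=d(h(y\exp\xi),h(y))$. There is $c>0$ such that $\nu(D(\xi,\cdot)>|\xi|^c)\leq|\xi|^c$ for all small $\xi\in\fn$.
\end{lemma}

\begin{proof}
Let $\beta(t,r)=\sup_{|\xi|\leq t}\nu(D(\xi,\cdot)>r)$. We first show that there are $\eps,K>0$ such that, for small $t$,
\begin{equation}\label{eq-beta}
\beta(t,r)\leq\eps\quad\Longrightarrow\quad\beta(t/K,Kr)\leq\beta(t,r)/2.
\end{equation}
Let $Y_1$ be the set of $y$ for which $D(\xi,y)>r$ on more than a tenth of the ball $|\xi|\leq t$. Then $\nu(Y_1)\leq10\beta(t,r)$. If $|\xi|/t$ is small and $y,y\exp\xi\notin Y_1$, then $D(\xi,y)\leq2r$, by the triangle inequality through a third point. By (T), for a large fixed $R$ the set $Y_2=\{P^R1_{Y_1}\geq1/2\}$ has measure at most $\nu(Y_1)/40$. If $y,y\exp\xi\notin Y_2$, some $\ga$ with $|\ga|\leq R$ takes both points outside $Y_1$. This gives \eqref{eq-beta}.

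Put $r(t)=\inf\{r:\beta(t,r)\leq\eps\}$, so that $r(t)\to0$ as $t\to0$. In view of \eqref{eq-beta}, it suffices to bound $r(t)$ by a positive power of $t$. If there is no such bound, there are $t_j\to0$ and $R_j\to\infty$ with $0<r(R_jt_j)\leq2r_j$, where $r_j=r(t_j)$. Choose $|\xi_j|\leq t_j$ with
\begin{equation}\label{eq-nonzero}
\nu(D(\xi_j,\cdot)>r_j/2)>\eps.
\end{equation}
Let $\Xi$ be the countable group of sequences in $N$ generated by the $\Ga$-translates of $(\exp\xi_j)$. For $u=(u_j)\in\Xi$ consider
$$\Delta_j(u,y)=r_j^{-1}F(y)^{-1}\bigl(h(yu_j)-h(y)\bigr)\in E.$$
By \eqref{eq-beta} these maps are tight, and the laws of their limits $\Delta(u,\cdot)$ are tight uniformly in $u$. The limit space carries an action of $\Ga\ltimes\Xi$. Since $F(yu_j)\to F(y)$, the limit $\Delta$ is an additive cocycle of $\Xi$, and it is $\Ga$-equivariant.

A tight cocycle is a coboundary \cite{MS}: $\Delta(u,y)=v(yu)-v(y)$. (Ergodicity of $\Xi$ is not needed. Let $\Xi$ act on $L^2$ of the skew product. The closed convex hull of the orbit of a Gaussian density contains an invariant vector. By tightness it is a probability density on each fiber, and one takes medians.) Let $\sigma_y$ be the law of $v(y')-v(y)$, where $y'$ ranges over the $\Xi$-ergodic component of $y$. It does not depend on the choice of $v$, so $\sigma_{\ga y}=\ga\sigma_y$. By (B), $\sigma_y$ is carried by $E^G$, and so it is constant in $y$. But $\sigma_{yu}$ is the translate of $\sigma_y$ by $-\Delta(u,y)$. Hence $\Delta=0$, contrary to \eqref{eq-nonzero}.
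\end{proof}

Let $h$ be as in the lemma and $v\in\fn^\la$, $\la\in\chi$. By the Borel--Cantelli lemma and (c), $h(x\exp v)=\Psi_x(f)$ for a unique $f\in E^a$. Recurrence and ergodicity of $\exp\ker\chi$ show that $f$ lies in $E^\chi$ and does not depend on $x$:
\begin{equation}\label{eq-leaf}
h(x\exp v)=\Psi_x(f(v)).
\end{equation}
The map $f$ is $A$-equivariant, so $f(sv)$ is smooth in $s>0$. Moving the starting point $x$, we see that for almost every $x$ the map $s\mapsto h(x\exp sv)$, $s\in\R$, agrees almost everywhere with a {\it smooth curve}. On $Y$ this holds for the vectors $g^{-1}v$, for almost all $g\in G$. These vectors span $V$.

Suppose that $W$ is framed. The flows of $\fn^G$ belong to $\cC$, so $h$ is smooth along them as well, by Proposition \ref{prop-H}. Write $\exp\xi$ as a product of flows of these two kinds, and recall that they preserve $\nu$. We get
\begin{equation}\label{eq-derivative}
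h(y\exp\xi)=\exp_{h(y)}\bigl(F(y)\,Dh(\xi)+o_P(|\xi|)\bigr),\qquad\xi\to0,
\end{equation}
where $Dh:\fn\to E$ is linear. By (B), it is $G$-equivariant and independent of $y$.

\begin{cor}\label{cor-full}
Suppose that $\hH$ contains a full map. Let $F\in\hH$ be arbitrary, with projection $h:Y\to M$. Then $Dh$ maps $V\subset\fn$ isomorphically onto $V\subset E$, and $F$ is full for every choice of formal charts. Moreover, $\cC$ normalizes $N$.
\end{cor}

\begin{proof}
If $Dh(v)=0$ with $v\in\fn^\la$, $\la\neq0$, then $DF(v)$ is a nilpotent element of $\mathfrak{sp}(E)$, and $F(x\exp sv)=F(x)\exp(sDF(v))$. Tightness forces $DF(v)=0$, and injectivity of $F$ gives $v=0$. This proves the first assertion. By \eqref{eq-leaf}, the curve $f(sv)$ lies in $\{v':\mu_{v'}=\mu_0\}$, and its tangent at $0$ is $Dh(v)$. So $F$ is full, by Lemma \ref{lem-stabilizer}.

Now let $F$ be the map used to define $N$, and let $c\in\cC$. Denote by $\tau$ the conjugate of $\exp v$ by $c$. Applying \eqref{eq-leaf} to $hc$ we get $h(\tau x)=\Psi_x(v')$, with $v'\in E^\chi$. Repeat the proof of Lemma \ref{lem-stabilizer} for the joining given by the graph of $\tau$. It shows that $\tau$ is given by a constant $\phi$. Its part of weight zero is trivial, because $a^i\tau a^{-i}\to1$. So $\tau\in N^\chi$.
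\end{proof}

\section{Homogeneity and compactness}\label{sec-hom}

From now on $\Ga$ satisfies (F), and $\hH$ contains a full map. Let $L=N\cC^0$ be the connected Lie group of automorphisms of $Y$ generated by $N$ and by the identity component of $\cC$. We write its action on the right. Its Lie algebra is $\fl=V\oplus\fc$, where $\fc=\op{Lie}\cC=\fl^G$.

\begin{thm}\label{thm-hom}
The space $Y$ is a finite union of quotients $\Lambda\backslash L$ by lattices, with the Haar measure. The groups $\Ga$ and $\cC$ act by affine maps. Each $\Lambda N$ is dense in $L$, and the Haar measure is the only probability measure on $Y$ invariant under both $\Ga$ and $N$.
\end{thm}

\begin{proof}
Let $F_w$, $w\in B$, be a chart of $\hH$ as in Proposition \ref{prop-deform}, with projections $h_w:Y\to M$. Let $N_0\subset N$ be a ball. For $y\in Y$, denote by $m_y$ the image of the normalized Lebesgue measure under
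$$N_0\times B\to M,\qquad(u,w)\mapsto h_w(yu).$$
For almost every $y$, this map is smooth along almost every line in $B$, and along almost every flow line of the vectors of a suitable basis of $V$. By Corollary \ref{cor-full}, the derivatives in these directions span the tangent space of $M$.

We use the following theorem of De Philippis and Rindler (\cite{DR}, \cite[Lemma 3.1]{DMR}). Let a finite measure on $\R^d$ be represented in $d$ ways as an integral of measures absolutely continuous with respect to length on fragments of Lipschitz curves, with tangents in $d$ linearly independent cones. Then it is absolutely continuous. Cut $N_0\times B$ into countably many measurable pieces on which the derivatives above are almost constant. We conclude that $m_y$ is absolutely continuous with respect to the volume.

Join $Y\times N_0\times B$ with itself relatively independently over $M$. By absolute continuity, the law of $(y,y')$ has a density with respect to $\nu\times\nu$. On the other hand, the law of $(yu,w,y'u',w')$ is the relatively independent self-joining of $Y\times B$ over $M$, which is $\Ga$-invariant. On almost every ergodic component of the latter, $w$ and $w'$ are constant, and $F_{w'}(y'u')=F_w(yu)z$ with a constant $z\in Z$. Both maps are injective, so the component is the graph of an element of $\cC$. Thus the orbit relation of $N\cC$ has positive $\nu\times\nu$-measure. It follows that some $L$-orbit has positive measure. Since $\Ga$ normalizes $L$ and is ergodic, finitely many orbits fill $Y$.

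By (B), the Lie algebra of the stabilizer is the same at all points. It is zero, as the action is faithful. The stabilizers are therefore lattices. The groups $\Ga$ and $\cC$ normalize $L$, so they act affinely.

Since $\ga(l)\in lN$ for $l\in L$, a finite index subgroup of $\Ga$ acts ergodically on $\overline{\Lambda N}\backslash L$, commuting with $L$. The group of all $L$-equivariant self-maps of this space acts freely and properly and preserves a finite volume, so it is a compact Lie group. By (F), which passes to finite index subgroups, the action is finite. The space is connected, and so it is a point.

Finally, an $N$-invariant measure on $\Lambda\backslash L$ lifts to a measure on the universal cover of $L$ which is invariant under $N$ on the right. There $N$ is closed and normal in a unimodular group, hence unimodular. So the lift is left invariant under $\overline{\Lambda N}=L$, and it is a Haar measure.
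\end{proof}

\begin{thm}\label{thm-compact}
The quotient $\cH/\cC$ is compact.
\end{thm}

\begin{proof}
Let $F_j\in\hH$, with projections $h_j$. By Lemmas \ref{lem-tight} and \ref{lem-charts}, we may assume that the $F_j$ and their formal charts $\psi^j$ are tight. Their limit is a $\Ga$-space $Y_\infty$ with an equivariant map $F_\infty$ to $\cF$ and formal charts. By (B), these charts differ by a constant formal map from those given by Lemma \ref{lem-charts} on the image of $F_\infty$. So $F_\infty$ is injective. Each $F_j$ is full, and the convergence in \eqref{eq-Psi} is uniform in measure. Hence $F_\infty$ is full too. By Theorem \ref{thm-hom}, $Y_\infty$ is a tame manifold, framed by its left invariant vector fields.

Approximate $F_\infty^{-1}$ in measure by maps $\cF\to Y_\infty$ which are continuous almost everywhere for the law of $F_\infty$, and compose them with $F_j$. A diagonal sequence gives maps $p_j:Y\to Y_\infty$ with defects tending to zero, such that the joint law of $(p_j,F_j)$ tends to that of $(\op{id},F_\infty)$. By Theorem \ref{thm-stab}, with $B$ a point, we may take the $p_j$ equivariant.

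We claim that $Dp_j$ is injective on $V$ for large $j$. Otherwise $p_j$, viewed on $X$, is invariant under the flow of some non-zero $v_j\in\fn^\la$, $\la\in\chi$. Rescale $v_j$ so that in \eqref{eq-leaf} we have $h_j(x\exp v_j)=\Psi^j_x(v_j')$ with $|v'_j|=1$. The left hand side and $h_j(x)$ become equal in the limit, since there $F_j$ is a function of $p_j$. We get $\Psi_x(v')=\Psi_x(0)$ with $|v'|=1$, contrary to (a).

So $Dp_j$ maps $V$ onto the non-trivial part of $\op{Lie}N_\infty$. The smooth curves $p_j(x\exp sv)$ are flow lines of $Dp_j(v)$. Therefore $(p_j)_*\nu$ is $N_\infty$-invariant, and by Theorem \ref{thm-hom} it is the Haar measure. In particular $F_\infty p_j$ is defined, and $d(F_j,F_\infty p_j)\to0$. By Proposition \ref{prop-deform}(ii), $F_j=F_j'p_j$ with $F_j'\to F_\infty$ in $\Map(Y_\infty,\cF)$. As $F_j$ is injective, $p_j$ is an isomorphism. For a large fixed $i$ we have $p_j^{-1}p_i\in\cC$, and $F_jp_j^{-1}p_i\to F_\infty p_i\in\hH$.
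\end{proof}

\section{Action and Maslov index}\label{sec-maslov}

In this section we prove Theorem \ref{thm-main}. Let $M$ be monotone, and let $E$ and $Y$ be given by Lemma \ref{lem-volume}.

\subsection{The moment map}

The class $c_1$ vanishes on the compact bundle of Lagrangian subspaces of $TM$. So $\om$ is exact there. Pulling back a primitive, we get a bounded $1$-form $\alpha$ on $\cF$ with $d\alpha=\om$. Any primitive of $\om$ on $\cF$ is closed on the fibers, and
\begin{equation}\label{eq-period}
\oint\alpha=-\kappa
\end{equation}
over the loop $\op{diag}(e^{is},1,\dots,1)$, $0\leq s\leq2\pi$, in a fiber. To see this, take a closed surface $\Sigma$ in $M$ with $c_1(\Sigma)\neq0$, trivialize $TM$ over the complement of a small disc, and apply Stokes' formula; the boundary loop has degree $-c_1(\Sigma)$.

Since $c_1\neq0$, we have $H^1(\cF,\R)=H^1(M,\R)$. The first cohomology of $\Ga$ with coefficients in any finite-dimensional real representation vanishes \cite[Chapter IX]{Ma}. So, after adding to $\alpha$ a closed form from $M$, we may assume that $\alpha-\ga^*\alpha=db_\ga$ for all $\ga$. The functions $b_\ga$ are Lipschitz. By \eqref{eq-tail}, they are integrable for the law of a fixed $F\in\hH$, and we normalize them to have mean zero. Then
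$$\ga(F,\tau)=(\ga\cdot F,\tau+b_\ga(F))$$
is an action of $\Ga$ on $\cP=\cF\times\R$, which preserves $\tilde\alpha=\alpha+d\tau$.

The lifts of the structure group which preserve $\tilde\alpha$ form a Lie group acting properly and cocompactly on $\cP$, and $\Ga$ normalizes it. So $\cP$ is tame. It is framed, as $T\cP=\ker\tilde\alpha\oplus\R$. The lifts of $Z$ commute with $\Ga$, because $\op{Hom}(\Ga,\R)=0$. Real cocycles over $Y$ are coboundaries, so each $F\in\hH$ has an equivariant lift to $\cP$, unique up to a constant. These lifts form an open subset $\tH\subset\Map(Y,\cP)$.

A tangent vector to $\tH$ is an equivariant vector field along a map. The value of $\tilde\alpha$ on it is a constant, by ergodicity. This defines a smooth $1$-form $\vartheta$ on $\tH$, invariant under $\cC$ and under the lifts of $Z$. Its differential is the pull-back of a symplectic form $\om_\cH$ on $\cH$, which is the restriction of $\om$ to the tangent spaces $E^G$. For $\zeta\in\fc$, the function $J_\zeta=\vartheta(\zeta)$ descends to $\cH$, and
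\begin{equation}\label{eq-moment}
dJ_\zeta=-i_\zeta\om_\cH.
\end{equation}
Extending it by zero on $V$, we regard $J$ as a $\cC$-equivariant map $\cH\to\fl^*$.

\begin{lemma}\label{lem-bracket}
For $h\in\cH$ and $u,v\in V$ we have
$$\om(Dh(u),Dh(v))=-\langle J(h),[u,v]\rangle.$$
In particular, the right hand side is a non-degenerate form on $V$.
\end{lemma}

\begin{proof}
Both sides are $G$-invariant, so we may assume that $u,v$ have non-zero weights. Let $\tilde h\in\tH$ be a lift of $h$. Starting from $x\in X$, follow the flows of $u,v,-u,-v$ for time $\eps$ each. By \eqref{eq-leaf}, the image under $\tilde h$ consists of four smooth arcs, with $C^2$-norms $O_P(1)$. They are tangent to $\ker\tilde\alpha$, since the invariant functional $\tilde\alpha\circ D\tilde h$ vanishes on $V$. By \eqref{eq-derivative}, the end point is displaced from the initial one by $\eps^2D\tilde h([u,v])+o_P(\eps^2)$. Close up the path by a geodesic. The integral of $\tilde\alpha$ over the resulting loop is $-\eps^2\langle J(h),[u,v]\rangle+o_P(\eps^2)$. By Stokes' formula it is also $\eps^2\om(Dh(u),Dh(v))+o_P(\eps^2)$. Non-degeneracy follows from Corollary \ref{cor-full}.
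\end{proof}

\subsection{The space $Y$ is a nilmanifold}

Let $\theta$ be the Maurer--Cartan form of $Y$. The $1$-form $\langle J,\theta\rangle+\vartheta$ on $Y\times\tH$ is basic for the action $c(y,h)=(cy,hc^{-1})$ of $\cC$. Its differential descends to a closed form $\Om$ on
$$\cM=(Y\times\cH)/\cC.$$
The action is proper and locally free, so $\cM$ is an orbifold, with tangent spaces $V\oplus E^G$. The two summands are $\Om$-orthogonal. By Lemma \ref{lem-bracket}, $\Om$ is symplectic.

Call a tensor on $\cM$ {\it invariant} if the coefficients of its pull-back to $Y\times\cH$, written in terms of $\theta$, do not depend on the point of $Y$. By Theorem \ref{thm-compact}, an invariant Riemannian metric is complete and has finite volume, and invariant forms are bounded. So Stokes' formula holds for invariant forms \cite{Ga}. In particular, $\Om^n$ has no invariant primitive.

\begin{prop}\label{prop-nil}
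The group $L$ is nilpotent, and every element of $\cC$ acts on $V\subset\fl$ with determinant $\pm1$.
\end{prop}

\begin{proof}
Let $\fr$ be the radical of $\fl$. The action of $\fg$ on $\fl/\fr$ is given by a homomorphism $\bar\sigma:\fg\to\fl/\fr$, which is fixed by $\cC$. Suppose that $\bar\sigma\neq0$.

There is a smooth $\cC$-equivariant family of homomorphisms $\sigma_h:\fg\to\fl$, $h\in\cH$, lifting $\bar\sigma$. Indeed, lift step by step along the derived series of $\fr$. At each step the lifts form a non-empty affine bundle over $\cH$, by Whitehead's lemmas. It has an equivariant section, since the action is proper. The left invariant vector fields $\sigma_h(\xi)$, $\xi\in\fg$, define an action of $\fg$ on $\cM$. They do not vanish for $\xi\neq0$, because $\bar\sigma(\xi)$ is not fixed by $G$.

The corresponding Lie derivatives $\mathcal L_\xi$ act on invariant forms pointwise over $\cH$, by representations of bounded dimension. So the projection onto the forms killed by $\fg$ is a polynomial in the Casimir operator, with constant term $1$. The Casimir operator is homotopic to zero, by Cartan's formula. Thus
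$$\Om=\Om_0+d\eta,$$
where $\Om_0$ and $\eta$ are invariant and $\mathcal L_\xi\Om_0=0$ for all $\xi$. At each point, $\Om_0(\xi,\xi')$ is an $\op{ad}$-invariant skew form on $\fg$, and hence it is zero. Therefore $i_{[\xi,\xi']}\Om_0=d(\Om_0(\xi',\xi))=0$, and $\Om_0$ is everywhere degenerate. But then $\Om^n=\Om^n-\Om_0^n$ has an invariant primitive, a contradiction.

So $\bar\sigma=0$, and $V=[\fg,\fr]$. Derivations map the radical into the nilradical, so $N$ lies in the nilradical of $L$. Since $\Lambda N$ is dense, $L$ is solvable, by Auslander's theorem \cite[Theorem 8.24]{Ra}. The product of a lattice in a connected solvable group with the nilradical is closed, by Mostow's theorem \cite[Theorem 3.3]{Ra}. Hence $L$ is nilpotent.

Consider the graded algebra $\op{gr}\fl$ of the lower central series, with the integral structure defined by $\Lambda$. Inner automorphisms act on it trivially. So the finite index subgroups of $\Ga$ and $\cC$ which preserve the component $\Lambda\backslash L$ act on it by integral automorphisms. The subspace $\op{gr}V$ is the sum of the images of the operators $\ga-1$, so it is rational. The assertion on determinants follows.
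\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}

Suppose that $\dim V=2m>0$. Fix a volume form on $V$ and define
$$t:\cH\to(0,\infty),\qquad t(h)=\bigl|\op{Pf}\,\langle J(h),[\cdot,\cdot]\rangle|_V\bigr|.$$
By Lemma \ref{lem-bracket} this function is positive and smooth, and by Proposition \ref{prop-nil} it is $\cC$-invariant. By Theorem \ref{thm-compact}, we can choose $h\in\cH$ where $t$ is minimal if $\kappa>0$, and maximal if $\kappa<0$.

The Pfaffian is a homogeneous polynomial of degree $m$ on $\fc^*$. Let $\zeta\in\fc$ be its logarithmic derivative at $J(h)$. Then
\begin{equation}\label{eq-critical}
J_\zeta(h)=m,\qquad d_hJ_\zeta=d_h\log t=0.
\end{equation}
By \eqref{eq-moment}, the flow of $\zeta$ fixes $h$. Let $(F,\tau)\in\tH$ be a lift of $h$. Then
\begin{equation}\label{eq-rotation}
F(y\exp s\zeta)=F(y)\exp sR
\end{equation}
for some $R\in\op{Lie}Z$. The group $\exp\R R$ preserves the law of $F$, so it is relatively compact. Differentiating the identity $h(y\exp s\zeta)=h(y)$ along $V$, we see that $R|_V$ is conjugate to $\op{ad}\zeta|_V$, which is nilpotent. Hence $R|_V=0$. Choose a compatible complex structure on $E^G$ in which $R=\op{diag}(ia_1,\dots,ia_{n-m})$, with real $a_k$.

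Integrate $\tilde\alpha$ along the curve $(F,\tau)(y\exp s\zeta)$, $0\leq s\leq T$. The result is $TJ_\zeta(h)$. The contribution of $d\tau$ is $O_P(1)$ as $T\to\infty$, because the flow preserves $\nu$. The contribution of $\alpha$ is given by \eqref{eq-period} and \eqref{eq-rotation}, up to a bounded error. Dividing by $T$ we obtain
\begin{equation}\label{eq-maslov}
m=J_\zeta(h)=-\frac{\kappa}{2\pi}\sum_ka_k.
\end{equation}
Thus $\kappa a_k<0$ for some $k$. Let $w\in E^G=T_h\cH$ be a corresponding unit eigenvector.

By \eqref{eq-rotation}, $R|_{E^G}$ is the linearization of the vector field $\zeta$ at $h$. The differential $d_hJ$ intertwines it with the coadjoint action of $\zeta$, which is nilpotent. Hence $d_hJ(w)=0$. Together with \eqref{eq-critical}, this shows that $\log t$ and $J_\zeta$ have the same second derivative in the direction $w$. By \eqref{eq-moment} this derivative equals $a_k$. It is negative if $\kappa>0$ and positive if $\kappa<0$, which contradicts the choice of $h$.

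Therefore $V=0$. Then $N$ is trivial, and $Y$ is finite by Theorem \ref{thm-hom}. So a finite index subgroup $\Ga'\subset\Ga$ fixes a point of $M$ and acts trivially on its tangent space. The group $\Ga'$ is finitely generated and has no non-trivial homomorphisms to $\R$. By Thurston's stability theorem \cite{Th}, it acts trivially on the connected manifold $M$. \qed

\end{document}
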